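# Short proofs of Young's theorems on area-minimizing ruled graphs in the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** R. Young characterized the area-minimizing graphical strips in the first Heisenberg group, and deduced that entire area-minimizing ruled intrinsic graphs are vertical planes. We give short proofs of both theorems, neither depending on the other. The first uses one explicit calibration and one explicit family of competitors. The second reduces to the triangle inequality in the plane, because a vertical translation can be cut off at arbitrarily small cost. This argument also solves the Bernstein problem for area-minimizing $C^1_{\mathbb H}$ graphs.

## 1. Introduction

The Heisenberg group $\mathbb H$ is $\mathbb R^3$ with the horizontal fields $X=\partial_x-\frac y2\partial_z$ and $Y=\partial_y+\frac x2\partial_z$. Write $Du=(Xu,Yu)$, in the sense of distributions. The perimeter of a set $E$ in an open set $\Omega$ is $P(E,\Omega)=|D1_E|(\Omega)$. A set $E$ of locally finite perimeter in $U$ is *minimizing in $U$* if $P(E,\Omega)\le P(F,\Omega)$ whenever $\Omega\subset U$ is bounded and open and $E\triangle F\Subset\Omega$.

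Put $t=\frac{xy}{2}-z$. Let $I$ be $[-1,1]$ or $\mathbb R$, and let $f\colon I\times\mathbb R\to\mathbb R$ be continuous. Its *intrinsic graph* is $\Sigma=\{y=f(x,t)\}$. The graph is called

- *area-minimizing* if its epigraph $E=\{y>f(x,t)\}$ is minimizing;
- *entire* if $I=\mathbb R$;
- *ruled* if it is a union of horizontal lines or, when $I=[-1,1]$, of horizontal segments joining the planes $x=\pm1$;
- a *graphical strip* if $I=[-1,1]$ and it is ruled by segments meeting the $z$-axis.

The main theorem of [Y] and its main application are the following.

**Theorem A** ([Y, Theorem 1.1]). *A graphical strip $\Sigma$ is area-minimizing in $U=\{|x|<1\}$ if and only if*
$$\Sigma=\bigcup_{z\in\mathbb R}\big[(-1,-\sigma(z),z),\,(1,\sigma(z),z)\big]$$
*for a function $\sigma\colon\mathbb R\to\mathbb R$ all of whose difference quotients lie in $[-2,2)$.*

**Theorem B** ([Y, Theorem 1.3]). *An entire area-minimizing ruled intrinsic graph is a vertical plane.*

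### Previous work

Young's proofs are the only ones I know at this generality. For sufficiency in Theorem A he uses monotone sets and the kinematic formula. For necessity he constructs piecewise ruled competitors implicitly, proves that they are graphs, and expands their area for Lipschitz boundary data. He then reduces the general case to that one. For Theorem B he classifies the blow-downs of ruled graphs and proves a closure theorem for minimizers. He excludes the non-planar limits by Theorem A and a separate argument for a degenerate limit.

Without the ruling hypothesis, entire stable graphs are known to be vertical planes when $f$ is $C^2$ [BSV], $C^1$ [GR], locally Lipschitz [NS], or in certain Sobolev classes [NSV]. There is a non-planar entire area-minimizing graph with $f$ of class $C^{1/2}$ [MSV].

### What is new

**Theorem A.** A calibration replaces the kinematic formula. Our competitors are geometrically Young's, but we parametrize them by a flow on the axis, which gives them a closed form. The graph property becomes a one-line inequality, and the second variation is read off from an exact area formula valid for every strip.

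**Theorem B.** The proof rests on a new inequality for arbitrary entire minimizers (Proposition 3). It needs no blow-down, closure theorem or classification of limits, and it does not use Theorem A.

The inequality also gives a new theorem. Recall that $f$ is of class $C^1_{\mathbb H}$ if $f$ and the distribution $f_x+(f^2/2)_t$ are continuous.

**Theorem C.** *Let $f\colon\mathbb R^2\to\mathbb R$ be continuous, with $|f(x,t+\varepsilon)-f(x,t)|=o(|\varepsilon|^{1/2})$ locally uniformly as $\varepsilon\to0$. If its intrinsic graph is area-minimizing, then it is a vertical plane. In particular, every entire area-minimizing $C^1_{\mathbb H}$ graph is a vertical plane.*

This answers questions raised in the introductions of [Y] and [NSV]. By [MSV], $o$ cannot be replaced by $O$.

Theorem A uses only standard calculus for Lipschitz maps. Theorem B also uses the coarea formula $|Du|(\Omega)=\int_{\mathbb R}P(\{u>s\},\Omega)\,ds$ of [FSS1]. No result of [Y] is used.

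## 2. Rulings and area

From now on we use the coordinates $(x,y,t)$. This change of coordinates preserves volume, and
$$X=\partial_x+y\partial_t,\qquad Y=\partial_y .$$
The horizontal lines of slope $m$ are the integral curves of $X+mY$. These are the curves $x\mapsto(x,g_x,g)$, where $g$ is a polynomial with $g_{xx}=m$. Accordingly, a *ruling* will mean a polynomial $g$ of degree at most $2$ with $g_x=f(x,g)$ on $I$. The graph $\Sigma$ is ruled exactly when the curves $t=g(x)$ cover $I\times\mathbb R$.

If two rulings agree at $x_0\in I$, so do their derivatives. Hence
$$\text{a difference of rulings that vanishes at }x_0\in I\text{ is a multiple of }(x-x_0)^2. \tag{1}$$

**Lemma 1.** *The rulings of a ruled graph can be listed without repetition as $g(\cdot,w)$, $w\in\mathbb R$, with coefficients Lipschitz in $w$. For each $x\in I$ the function $g(x,\cdot)$ is nondecreasing and onto $\mathbb R$, and $g_w>0$ almost everywhere.*

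*Proof.* By (1), the rulings are totally ordered on $I$. So $w(g)=\int_{-1}^1g\,dx$ is an increasing isometry from the set of rulings, with the $L^1[-1,1]$ distance, into $\mathbb R$. Its image is closed, since a limit of rulings is a ruling. The image has no maximum, minimum or gap, since a ruling passes through every point of $I\times\mathbb R$. So the image is $\mathbb R$.

The coefficients are Lipschitz in $w$ because all norms on quadratic polynomials are equivalent. For almost every $w$, the polynomial $g_w(\cdot,w)$ is nonnegative on $I$ and has integral $1$ over $[-1,1]$. It is therefore positive almost everywhere. ∎

Put $L(m)=\sqrt{1+m^2}$, so that $L''=L^{-3}>0$. The next lemma is the usual area formula in Lagrangian coordinates (compare [NS]).

**Lemma 2.** *Let $J$ be a closed interval and $G\colon J\times\mathbb R\to\mathbb R$. Suppose that $G$ and $G_x$ are locally Lipschitz and that each $G(x,\cdot)$ is nondecreasing and onto. Put*
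$$j=(x,G_x,G),\qquad E_G=\{j(x,w)+(0,s,0):s>0\}.$$
*Then $j$ is injective on $\{G_w>0\}$, and over the interior of $J$,*
$$D1_{E_G}=j_\#\big((-G_{xx},1)\,G_w\,dx\,dw\big),\qquad |D1_{E_G}|=j_\#\big(L(G_{xx})\,G_w\,dx\,dw\big).$$
*Over a left or right endpoint $x_0$ of $J$, the measure $D1_{E_G}$ is $\pm(1,0)\,dy\,dt$ on the slice $E_G\cap\{x=x_0\}$.*

*Proof.* Injectivity follows from monotonicity. The map $(x,w,s)\mapsto j(x,w)+(0,s,0)$, $s\ge0$, is proper and locally Lipschitz. Its Jacobian $-G_w$ has constant sign, and it covers almost every point of $E_G$ exactly once. By Stokes' theorem, the Euclidean gradient of $1_{E_G}$ consists of the terms on the end slices and the push-forward under $j$ of
$$j_w\times j_x=(G_xG_{xw}-G_{xx}G_w,\ G_w,\ -G_{xw}).$$
Take scalar products with $X=(1,0,G_x)$ and $Y=(0,1,0)$ to get the first formula. The second follows by injectivity. ∎

For a ruled graph we have $E=E_g$, so $E$ has locally finite perimeter.

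## 3. Proof of Theorem A

For a graphical strip $f(0,\cdot)=0$, so
$$g(x,w)=q(w)+\tfrac12m(w)x^2$$
with $q$ and $m$ Lipschitz. In the coordinates $(x,y,z)$, this ruling joins $(-1,-m,-q)$ to $(1,m,-q)$. The function $q$ is nondecreasing and onto. By (1), $q+m/2=g(1,\cdot)$ is strictly increasing.

The condition in Theorem A is equivalent to
$$m'\le2q'\quad\text{almost everywhere.}\tag{2}$$
Indeed, (2) gives $-2\Delta q<\Delta m\le2\Delta q$ for the increments over any nondegenerate interval. Then $q$ is bijective, and $\sigma(-q)=m$ defines the required function. Conversely, the condition in the theorem gives $m=\sigma(-q)$ with $\sigma$ a $2$-Lipschitz function, which implies (2).

### Sufficiency

We calibrate $E$ by a field of horizontal lines, a standard device (see [BSV, MV]). For $|x|<1$, the equation
$$M=\sigma\big(xy-t-\tfrac12Mx^2\big)\tag{3}$$
is a fixed-point equation for a contraction with constant $x^2$. It defines a locally Lipschitz function $M$ on $U$, and $M=m$ on each ruling.

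For a constant $c$, the field $X+cY$ annihilates $xy-t-\frac12cx^2$. So $M$ is constant along the horizontal line of slope $M(p)$ through any point $p$. Thus $XM+M\,YM=0$ almost everywhere. The unit vector $V=(-M,1)/L(M)$ therefore satisfies
$$XV_1+YV_2=-L(M)^{-3}(XM+M\,YM)=0 .$$
By Lemma 2, $D1_E=V|D1_E|$ in $U$.

Let $E\triangle F\Subset\Omega\subset U$ with $P(F,\Omega)<\infty$. Choose $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near the closure of $E\triangle F$. Integration by parts gives $\int\chi V\cdot dD(1_F-1_E)=0$. Hence
$$\int\chi\,d|D1_E|=\int\chi V\cdot dD1_F\le\int\chi\,d|D1_F|.$$
The two perimeter measures agree where $\chi\ne1$, so $P(E,\Omega)\le P(F,\Omega)$.

### Necessity

We slide the two halves of the strip along the axis in opposite directions. Fix $0<r<1$ and $\tau\in C_c^\infty(\mathbb R)$. Let $T_\varepsilon$ be the flow of the vector field $\tau$ on $\mathbb R$, and put $d_\varepsilon(w)=T_\varepsilon(q(w))-q(w)$. Choose $[w_0,w_1]$ so that $\tau(q)$, and hence $d_\varepsilon$, vanishes outside it. Define
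$$G^\pm(x,w)=g(x,w)+\tfrac12\,d_{\pm\varepsilon}(w)\,\big(1-|x|/r\big)_+^2,\qquad 0\le\pm x\le1 .$$

Since $d_{\pm\varepsilon}'\ge-q'$ and $g_w=(1-x^2)q'+x^2(q+m/2)'$, we have
$$G^\pm_w\ge\big(1-x^2-\tfrac12(1-|x|)^2\big)q'\ge0 .$$
So Lemma 2 applies to both halves. Let $F=E_{G^+}\cup E_{G^-}$. Then $E\triangle F\Subset U$, because $G^\pm=g$ outside $[-r,r]\times[w_0,w_1]$.

At $x=0$,
$$(G^+_x,G^+)=\Big(\frac{q-T_\varepsilon q}{r},\frac{q+T_\varepsilon q}{2}\Big),\qquad (G^-_x,G^-)=\Big(\frac{T_{-\varepsilon}q-q}{r},\frac{T_{-\varepsilon}q+q}{2}\Big).$$
Replacing $q$ by $T_\varepsilon q$ in the second pair gives the first. So the two halves have the same slice at $x=0$, and $F$ has no perimeter on that plane.

On $0<x<r$ the slope $G^+_{xx}$ equals $\tilde m=m+d_\varepsilon/r^2$, and $\int_0^rG^+dx=rq+r^3\tilde m/6$. By Lemma 2, the area over $[0,r]\times[w_0,w_1]$ is
$$rA(\varepsilon)+\frac{r^3}{6}\int_{w_0}^{w_1}L(\tilde m)\,\tilde m'\,dw,\qquad\text{where } A(\varepsilon)=\int_{w_0}^{w_1}L\Big(m+\frac{d_\varepsilon}{r^2}\Big)q'\,dw .$$
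The second term depends only on the endpoint values of $\tilde m$, so it is independent of $\varepsilon$. The left half gives the same expression with $-\varepsilon$. For a sufficiently large $\Omega$, we obtain
$$P(F,\Omega)-P(E,\Omega)=r\big(A(\varepsilon)+A(-\varepsilon)-2A(0)\big).$$

If $E$ is minimizing, it follows that $A''(0)\ge0$. The first two $\varepsilon$-derivatives of $d_\varepsilon$ at $0$ are $\tau(q)$ and $\tau(q)\tau'(q)$. One integration by parts gives
$$
\begin{aligned}
0\le A''(0)&=\int\Big(\frac{L''(m)\tau(q)^2}{r^4}+\frac{L'(m)\tau(q)\tau'(q)}{r^2}\Big)q'\,dw\\
&=\frac1{2r^4}\int L''(m)\,\tau(q)^2\,(2q'-r^2m')\,dw .
\end{aligned}
$$
Let $r\to1$, and then let $\tau$ decrease to $1_{[a,b]}$. We obtain
$$\int_{q^{-1}[a,b]}L''(m)\,(2q'-m')\,dw\ge0\qquad\text{for all }a\le b.\tag{4}$$
On an interval where $q$ is constant, $m$ is strictly increasing, so (4) with $a=b$ excludes such intervals. Hence every compact interval has the form $q^{-1}[a,b]$, and (4) gives (2). ∎

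**Remark.** For $\sigma(z)=-2z$, equation (3) gives $M=2(t-xy)/(1-x^2)$. This field calibrates $E_G$ for every $G=a(w)(1-x)^2+b(w)(1+x)^2$ with $a,b$ Lipschitz, increasing and onto. All these graphs are bounded by the same two lines $\{x=\pm1,\ t=\pm y\}$. This recovers Young's non-uniqueness theorem [Y, Theorem 1.2].

## 4. Proof of Theorem B

Let $\pi(x,y,t)=(x,y)$, and write $\|\cdot\|$ for the total variation of a vector measure on $\mathbb R^2$. The next proposition says that any weighted piece of an entire minimizing boundary projects to a length-minimizing current in the plane.

**Proposition 3.** *Let $E$ be minimizing in $\mathbb H$. Let $\phi\ge0$ be integrable with respect to $|D1_E|$, and put $\mu=\pi_\#(\phi\,D1_E)$. Then, for every compactly supported $v\in BV(\mathbb R^2)$,*
$$\int\phi\,d|D1_E|\le\|\mu+\nabla v\| .$$

The idea of comparing a minimizer with its cut-off translates comes from Euclidean variational problems; see Savin and Valdinoci [SV]. We make the cut-off with a contact vector field, as in [KR].

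*Proof.* If $u-1_E$ has compact support in a bounded open set $\Omega$, then the sets $\{u>s\}$, $0<s<1$, are competitors for $E$. The coarea formula gives
$$P(E,\Omega)\le|Du|(\Omega).\tag{5}$$
Let $Q_R=\{|x|<R,\ |y|<R,\ |t|<R^2\}$. Apply (5) to $u=(1-\chi)1_E$, where $0\le\chi\le1$ is a fixed cut-off function equal to $1$ on $Q_3$. This gives $P(E,Q_3)\le\int|D\chi|$, a bound independent of $E$.

*Step 1: cutting off a vertical translation.* Fix $k\in C_c^\infty(Q_3)$ with $k=1$ on $Q_2$. Let $\Phi_s$ be the flow of
$$W=k\,\partial_t+(Xk)Y-(Yk)X .$$
On $Q_2$ we have $W=\partial_t$. For $\theta=dt-y\,dx$, Cartan's formula gives $\mathcal L_W\theta=k_t\theta$. So $\Phi_s$ preserves $\ker\theta=\operatorname{span}(X,Y)$.

By the chain rule, there are $2\times2$ matrices $N_s(p)$, smooth in $(s,p)$ and with $N_0$ the identity, such that
$$D(u\circ\Phi_s^{-1})=(\Phi_s)_\#(N_s\,Du).$$
This holds for smooth $u$, and hence in distributions for all $u\in L^1_{\rm loc}$. Writing $D1_E=\nu|D1_E|$ with $|\nu|=1$, we get
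$$P(\Phi_sE,Q_3)=\int_{Q_3}|N_s\nu|\,d|D1_E| .$$
For $|s|\le s_0$ the integrand is smooth in $s$, with uniformly bounded second derivative. The integral is least at $s=0$. Therefore
$$P(\Phi_sE,Q_3)\le P(E,Q_3)+Cs^2\qquad(|s|\le s_0),$$
where $s_0>0$ and $C$ are independent of the minimizer $E$.

The dilation $\delta_R(x,y,t)=(Rx,Ry,R^2t)$ multiplies perimeter by $R^3$. Apply the last estimate to the minimizer $\delta_{1/R}E$, and put $E_h=\delta_R\Phi_{h/R^2}\delta_{1/R}E$. For fixed $H$, all large $R$ and all $0\le h\le H$, we obtain
$$E_h=E+(0,0,h)\ \text{ in }Q_R,\qquad P(E_h,Q_{3R})\le P(E,Q_{3R})+\frac{CH^2}{R}.\tag{6}$$
Moreover, all the $E_h$ agree with $E$ outside one compact subset of $Q_{3R}$.

*Step 2: averaging.* By approximation in $L^1(|D1_E|)$ and homogeneity in $(\phi,v)$, we may assume that $0\le\phi\le1$ and that $\phi$ has bounded support, contained in $\{|t|\le c\}$. Fix $H>2c$, let $J=(c,H-c)$, and take $R$ large. Put
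$$u=\int_0^H1_{E_h}\,dh+v(x,y)1_J(t),\qquad \phi_h(x,y,t)=\phi(x,y,t-h)1_J(t).$$
If $|t|\le c$, then $t+[0,H]\supset J$. So (6) and Fubini's theorem give
$$\int_0^H\phi_h\,D1_{E_h}\,dh=\mu\otimes1_J\,dt,\qquad \int_0^H\!\!\int\phi_h\,d|D1_{E_h}|\,dh=|J|\int\phi\,d|D1_E| .$$
Consequently
$$Du=\int_0^H(1-\phi_h)\,D1_{E_h}\,dh+(\mu+\nabla v)\otimes1_J\,dt+(yv,0)\otimes\partial_t1_J .$$
Apply (5) to $u/H$ in $Q_{3R}$, and use (6). The terms $H\,P(E,Q_{3R})$ cancel, leaving
$$0\le\frac{CH^3}{R}+(H-2c)\Big(\|\mu+\nabla v\|-\int\phi\,d|D1_E|\Big)+2\int|yv|\,dx\,dy .$$
Let $R\to\infty$. Then divide by $H-2c$ and let $H\to\infty$. ∎

**Proof of Theorem B.** List the rulings as in Lemma 1. The ruling $g(\cdot,w)$ projects to the line $\ell_w=\{y=g_x(x,w)\}$, whose slope $m(w)$ is continuous in $w$.

Suppose that $m(w_1)<m(w_2)$. Choose $0<\eta<|w_1-w_2|$ so that $m(w_1+s)<m(w_2+s)$ for $0\le s\le\eta$. The lines $\ell_{w_1+s}$ and $\ell_{w_2+s}$ cross at some $x=c(s)$. Let $\gamma_s$ be the broken line that follows the first over $[c(s)-1,c(s)]$ and the second over $[c(s),c(s)+1]$. Let $\beta_s$ be the chord joining its endpoints, and let $\Delta_s$ be the triangle between them. With $n$ denoting upward unit normals,
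$$\nabla1_{\Delta_s}=n\,\mathcal H^1|_{\gamma_s}-n\,\mathcal H^1|_{\beta_s}.$$

Put $\phi=1/g_w$ on the pieces of rulings just used, and $\phi=0$ elsewhere. By Lemmas 1 and 2, this defines $\phi$ almost everywhere with respect to $|D1_E|$, and
$$\int\phi\,d|D1_E|=\int_0^\eta\operatorname{length}(\gamma_s)\,ds,\qquad \mu=\int_0^\eta n\,\mathcal H^1|_{\gamma_s}\,ds .$$
Proposition 3 with $v=-\int_0^\eta1_{\Delta_s}\,ds$ gives
$$\int_0^\eta\operatorname{length}(\gamma_s)\,ds\le\int_0^\eta\operatorname{length}(\beta_s)\,ds .$$
This contradicts the strict triangle inequality.

So all rulings have the same slope. The difference of any two is then affine and does not change sign on $\mathbb R$, so it is constant. Thus all the lines $\ell_w$ coincide, and $\Sigma$ is the vertical plane over this line. ∎

## 5. Proof of Theorem C

This section is not needed for Theorems A and B.

If $f$ is of class $C^1_{\mathbb H}$, then it satisfies the stated little Hölder condition and its graph is an intrinsic regular surface ([ASV, BS]; see also [ADD]). In particular, its epigraph has locally finite perimeter [FSS2]. So it suffices to prove the first assertion.

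Let $g\in C^1[a,b]$ solve $g'=f(x,g)$. We show that $g'$ is affine. Put $S=(a,b)\times\mathbb R$. Let $\ell$ be the affine function agreeing with $g'$ at $a$ and $b$, and let $\lambda$ be the length of its graph over $[a,b]$. Let $\rho_\varepsilon$ be a standard mollifier supported in $[-\varepsilon,\varepsilon]$, and set
$$\phi=1_{(a,b)}(x)\,\rho_\varepsilon(t-g(x)),\qquad u_\varepsilon(x,y)=\int\phi\,1_E\,dt .$$
The support of $\phi$ meets $\Sigma$ in a bounded set, so $\phi$ is integrable with respect to $|D1_E|$. Let $\mu=\pi_\#(\phi\,D1_E)$. Since $Y\phi=0$, the product rule gives, in $S$,
$$\nabla u_\varepsilon=\mu+(e,0),\qquad e(x,y)=(y-g'(x))\int\rho_\varepsilon'(t-g(x))\,1_E\,dt .$$

By hypothesis,
$$\omega:=\sup\{|f(x,g(x)+s)-g'(x)|:a\le x\le b,\ |s|\le\varepsilon\}=o(\sqrt\varepsilon).$$
Where $|y-g'(x)|>\omega$, the function $1_E$ is constant for $|t-g(x)|\le\varepsilon$. There $e=0$ and $u_\varepsilon=1_{\{y>g'(x)\}}$. Elsewhere $|e|\le C\omega/\varepsilon$. Hence $\|e\|_{L^1(S)}=O(\omega^2/\varepsilon)\to0$, and $u_\varepsilon\to1_{\{y>g'(x)\}}$ in $L^1_{\rm loc}(S)$.

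The function $v=1_S\,(1_{\{y>\ell(x)\}}-u_\varepsilon)$ is in $BV(\mathbb R^2)$ and has compact support. Its jumps along $\partial S$ have total mass at most $4\omega$. By Proposition 3,
$$|\nabla u_\varepsilon|(S)\le\int\phi\,d|D1_E|+\|e\|_{L^1}\le\|\mu+\nabla v\|+\|e\|_{L^1}\le\lambda+2\|e\|_{L^1}+4\omega .$$
By lower semicontinuity, the Euclidean perimeter of $\{y>g'(x)\}$ in $S$ is at most $\lambda$. So the graph of $g'$ is no longer than its chord, and $g'=\ell$.

By Peano's theorem, a maximal solution of $g'=f(x,g)$ passes through every point of $\mathbb R^2$. We have shown that it is a polynomial of degree at most $2$. It cannot blow up in finite time, so it is defined on all of $\mathbb R$. Thus $\Sigma$ is ruled, and Theorem B applies. ∎

## References

[ADD] G. Antonelli, D. Di Donato, S. Don, *Distributional solutions of Burgers' type equations for intrinsic graphs in Carnot groups of step 2*, arXiv:2008.00519.

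[ASV] L. Ambrosio, F. Serra Cassano, D. Vittone, *Intrinsic regular hypersurfaces in Heisenberg groups*, J. Geom. Anal. 16 (2006).

[BS] F. Bigolin, F. Serra Cassano, *Distributional solutions of Burgers' equation and intrinsic regular graphs in Heisenberg groups*, J. Math. Anal. Appl. 366 (2010).

[BSV] V. Barone Adesi, F. Serra Cassano, D. Vittone, *The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations*, Calc. Var. Partial Differential Equations 30 (2007).

[FSS1] B. Franchi, R. Serapioni, F. Serra Cassano, *Meyers–Serrin type theorems and relaxation of variational integrals depending on vector fields*, Houston J. Math. 22 (1996).

[FSS2] B. Franchi, R. Serapioni, F. Serra Cassano, *Rectifiability and perimeter in the Heisenberg group*, Math. Ann. 321 (2001).

[GR] M. Galli, M. Ritoré, *Area-stationary and stable surfaces of class $C^1$ in the sub-Riemannian Heisenberg group $\mathbb H^1$*, Adv. Math. 285 (2015).

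[KR] A. Korányi, H. M. Reimann, *Foundations for the theory of quasiconformal mappings on the Heisenberg group*, Adv. Math. 111 (1995).

[MSV] R. Monti, F. Serra Cassano, D. Vittone, *A negative answer to the Bernstein problem for intrinsic graphs in the Heisenberg group*, Boll. Unione Mat. Ital. (9) 1 (2008).

[MV] R. Monti, G. Vianello, *Plateau's problem for intrinsic graphs in the Heisenberg group*, arXiv:2507.17714.

[NS] S. Nicolussi, F. Serra Cassano, *The Bernstein problem for Lipschitz intrinsic graphs in the Heisenberg group*, Calc. Var. Partial Differential Equations 58 (2019).

[NSV] S. Nicolussi Golo, F. Serra Cassano, M. Vedovato, *The Bernstein problem for Sobolev intrinsic graphs in the Heisenberg group*, arXiv:2508.13717.

[SV] O. Savin, E. Valdinoci, *Some monotonicity results for minimizers in the calculus of variations*, J. Funct. Anal. 264 (2013); arXiv:1209.1517.

[Y] R. Young, *Area-minimizing ruled graphs and the Bernstein problem in the Heisenberg group*, Calc. Var. Partial Differential Equations 61 (2022); arXiv:2105.08890.
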